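\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{thmzero}{Theorem 0}
\newtheorem*{thmone}{Theorem 1}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\operatorname{e}}

\begin{document}
\title{Linear equations in primes whose $3x+1$ orbits reach $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large odd integer is a sum of three primes that satisfy the Collatz conjecture, and we give an asymptotic formula for the number of representations. These primes also contain arithmetic progressions of every length. More generally, the Green--Tao--Ziegler theorem on linear equations in primes remains valid when each prime is confined to an arbitrary union of components of the $3x+1$ graph. The main step is to show that the difference between the von Mangoldt function and its Cram\'er model stays Gowers uniform, of every order, after multiplication by a bounded function that is constant along orbits.
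\end{abstract}
\maketitle

\section{Introduction}
The $3x+1$ map $T$ sends an even integer $n$ to $n/2$ and an odd integer $n$ to $(3n+1)/2$. Let $\cA$ be the set of positive integers whose orbit under $T$ contains $1$. The Collatz conjecture asserts that every positive integer belongs to $\cA$; see the survey~\cite{Lag}. Terras~\cite{Ter} and Everett~\cite{Eve} showed that almost every orbit falls below its starting point. Krasikov and Lagarias~\cite{KL} proved that $\cA$ has at least $N^{0.84}$ elements up to $N$, for large $N$. Tao~\cite{Tao} obtained the following result on typical orbits.

\begin{thmzero}[Tao]
If $g(n)\to\infty$, then $\min_jT^jn<g(n)$ for all $n$ outside a set of logarithmic density zero.
\end{thmzero}

Statements of this kind say nothing about the primes, which could all be exceptional. On the other hand, the Collatz conjecture predicts that every additive theorem on primes holds for the primes in $\cA$. The basic test cases are Vinogradov's three primes theorem and the work of Green, Tao and Ziegler~\cite{GT,GTZ} on linear equations in primes.

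Analogous questions have been answered for primes with conditions on their digits. Mauduit and Rivat~\cite{MR} determined the distribution of the sum of digits of primes in residue classes. Leng and Sawhney~\cite{LS} proved a three primes theorem for primes with a missing digit in a large base, and Menon~\cite{Men} established Gowers uniformity for primes with restricted sum of digits. We know of no such result for the condition $p\in\cA$. Our main theorem provides one.

\begin{thmone}
Every sufficiently large odd integer is a sum of three primes belonging to $\cA$. More precisely, let $\delta(N)$ be the proportion of the integers $1,\dots,N$ that lie in $\cA$. Then $\liminf\delta(N)>0$ and
\[
\sum_{\substack{p_1+p_2+p_3=N\\p_1,p_2,p_3\in\cA}}\log p_1\log p_2\log p_3=\Bigl(\tfrac12\,\delta(N)^3\,\mathfrak S(N)+o(1)\Bigr)N^2,
\]
where $\mathfrak S(N)=\prod_{p\mid N}\bigl(1-(p-1)^{-2}\bigr)\prod_{p\nmid N}\bigl(1+(p-1)^{-3}\bigr)$. Moreover, for every $k\ge3$ and large $N$, the primes in $\cA$ up to $N$ contain $\gg_kN^2/(\log N)^k$ arithmetic progressions of length $k$.
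\end{thmone}

The result is unconditional. It comes from a formula for all linear systems of finite complexity and all $T$-invariant sets (Theorem~\ref{thm:linear}).

The main difficulty is the length of the orbits. A typical $n\le N$ needs about $4.8\log_2N$ steps to become small, as Inselmann~\cite{Ins} has shown. Equidistribution modulo powers of $2$ can describe at most $\log_2N$ of these steps. We therefore divide the orbit into stretches. Once two small integers are known at the beginning of a stretch, its course is a function of $\alpha n\bmod1$ for a number $\alpha=3^a/2^b$. We call such a function a \emph{window}. An invariant function thus becomes a short sum of products of windows.

In the type~I and type~II sums for such a product, we remove all windows but one by shifting the variable along their approximate periods. M\"ullner and Spiegelhofer~\cite{MS}, building on Mauduit and Rivat, used shifts of this kind, together with an average over the step length, to cut away a block of binary digits. Spiegelhofer~\cite{Spi} iterated the procedure and arrived at a Gowers norm of the remaining block. In those papers the remaining block is shown to be pseudorandom. We have no such information about our windows, so we use the inequality in the opposite direction, and replace each window in turn by a dual function. This device is called stashing in~\cite{Man}; see also~\cite{PP}. It leaves an expression that is controlled by a Gowers norm of the primes alone, to which a theorem of Leng~\cite{Len} applies.

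\begin{notation}
We write $[N]=\{1,\dots,\lfloor N\rfloor\}$, $\T=\mathbb R/\Z$ and $\e(x)=\exp(2\pi ix)$. The distance from $x$ to $\Z$ is $\|x\|$, and $\E$ denotes an average. A function $f$ on the positive integers is \emph{invariant} if $|f|\le1$ and $f\circ T=f$. The integer $N$ is always large, and
\[
\lambda=\log_2N,\qquad\cL=\log\log N,\qquad Q=\exp\bigl((\log N)^{1/10}\bigr).
\]
The von Mangoldt function is $\Lambda$, and $\Lambda_w(n)=\prod_{p<w}\frac p{p-1}1_{p\nmid n}$ is its Cram\'er model. The Gowers norm $\|F\|_{U^s[N]}$ is the $2^s$-th root of the average of $\prod_{\omega\in\{0,1\}^s}\mathsf C^{|\omega|}F(x+\omega\cdot h)$ over all cubes $(x+\omega\cdot h)_\omega$ in $[N]$, where $\mathsf C$ is complex conjugation. On a torus we use Haar measure.

We write $X\lesssim Y$ if $X\le\exp(\cL^C)Y$ for some constant $C$. All constants, including the small positive constants $c$, may depend on fixed parameters such as $s$ and on the constants in the hypotheses. They never depend on the invariant functions.
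\end{notation}

\section{Results and structure of the proofs}
Let $\psi_1,\dots,\psi_t\colon\Z^d\to\Z$ be affine forms whose linear parts are fixed, nonzero and pairwise non-proportional. Their constant terms may depend on $N$. Put $\beta_p=\E_{n\in(\Z/p\Z)^d}\prod_i\frac p{p-1}1_{p\nmid\psi_i(n)}$. Then $\beta_p=1+O(p^{-2})$.

\begin{theorem}\label{thm:linear}
Let $f_1,\dots,f_t$ be invariant, and let $\Omega\subseteq[-N,N]^d$ be a convex set with $\psi_i(\Omega)\subseteq[1,N]$ for all $i$. Then
\[
\sum_{n\in\Omega\cap\Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))f_i(\psi_i(n))=\prod_p\beta_p\sum_{n\in\Omega\cap\Z^d}\prod_{i=1}^tf_i(\psi_i(n))+o(N^d),
\]
uniformly in the $f_i$, in $\Omega$ and in the constant terms.
\end{theorem}

This formula rests on the following uniformity estimate.

\begin{theorem}\label{thm:gowers}
Let $s\ge2$. There is $c>0$ such that, for all $A>0$, all invariant $f$ and $2\le w\le Q$,
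\[
\|(\Lambda-\Lambda_w)f\|_{U^s[N]}\ll_Aw^{-c}+(\log N)^{-A}.
\]
\end{theorem}

The constant is ineffective because we use Siegel's theorem. Following Tao and Ter\"av\"ainen~\cite[Definition~2.1]{TT}, fix a small constant $c_0>0$. There is at most one primitive real character $\chi$ of conductor $q<Q$ whose $L$-function has a real zero $\beta>1-c_0/\log Q$. Put $\Lambda_S(n)=\Lambda_Q(n)(1-\chi(n)n^{\beta-1})$ if it exists, and $\Lambda_S=\Lambda_Q$ otherwise.

To state the main technical result we need two definitions. Let $s\ge2$. A function $D\colon\Z\to\mathbb C$ is \emph{$s$-cylindrical} if $D(h_1+\dots+h_s)$ is an average, with respect to a probability measure, of products $D_1(h)\cdots D_s(h)$ on $\Z^s$ in which $|D_i|\le1$ and $D_i$ does not depend on $h_i$.

Next, put $\varepsilon=10^{-4}$ and $\Delta=\cL^4$. For pairs of integers $(a_i,b_i)_{0\le i\le I}$ with $a_0=b_0=0$, write
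\[
\theta_i=3^{a_i}2^{-b_i}=2^{-u_i},\quad t_i=\min(u_i,\lambda-u_i),\quad L_i=b_{i+1}-b_i,\quad K_i=2^{L_i},\quad\alpha_i=\theta_i/K_i.
\]
We call the sequence a \emph{path} if $I$ is the least index with $\lambda-u_I<\Delta$ and
\[
L_0=\lceil6\Delta\rceil,\qquad L_i=\lfloor\varepsilon t_i\rfloor\quad(1\le i<I),\qquad0\le a_{i+1}-a_i\le0.52L_i\quad(0\le i<I).
\]
Since $0.52\log_23<5/6$, every path satisfies
\begin{equation}\label{eq:steps}
L_i/6\le u_{i+1}-u_i\le L_i.
\end{equation}
We call $t_i$ the \emph{depth} of $i$. For $1\le i<I$ we have $t_i\ge\Delta$ and $u_{i+1}-u_i\ge\varepsilon t_i/7$. Hence there is an absolute constant $J$ such that at most $J$ of these indices have their depth in any given interval $[x,900x]$. In particular $I\ll\cL$, so that $X\lesssim1$ implies $X^I\lesssim1$.

\begin{prop}\label{prp:windows}
Let $s\ge2$. For every large $N$ there is a choice of $\Lambda^\sharp\in\{\Lambda_Q,\Lambda_S\}$ such that
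\begin{equation}\label{eq:windows}
\Bigl|\sum_{n\le N}(\Lambda-\Lambda^\sharp)(n)\,D(n)\prod_{1\le i<I}W_i(\alpha_in)\Bigr|\le N\exp(-\cL^5)
\end{equation}
for every path, every $s$-cylindrical $D$, and all $W_i\colon\T\to[0,1]$ with Lipschitz constant at most $\exp(\cL^5)K_i$.
\end{prop}

The next proposition lets us pass from $\Lambda^\sharp$ to $\Lambda_w$.

\begin{prop}\label{prp:fibres}
Let $s\ge2$, let $H$ be an integer with $2\le H\le Q$, and put $j=\lceil6\log_2H\rceil$. Assume that $g\colon\Z\to[-1,1]$ satisfies
\begin{equation}\label{eq:corr}
\Bigl|\E_{x\in[N],\;x\equiv r\bmod2^j}\prod_{h\in\mathcal B}g(x+h)\Bigr|\le\frac1H
\end{equation}
for all $r$ and all sets $\mathcal B\subseteq[sH]$ with $2^s$ elements. Then $\sum_{n\le N}g(n)f(n)D(n)\ll NH^{-c}$ for all invariant $f$ and all $s$-cylindrical $D$.
\end{prop}

Finally, two facts about integers are needed for the main terms.

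\begin{prop}\label{prp:merge}
The set of $n$ such that $T^jn=T^j(n+1)$ for some $j$ has natural density $1$.
\end{prop}

\begin{prop}\label{prp:density}
We have $\liminf\delta(N)>0$.
\end{prop}

We prove both for completeness and claim no priority for them. The merging of consecutive integers was studied by Garner~\cite{Gar} and Gao~\cite{Gao}. We deduce Proposition~\ref{prp:density} from the mixing estimate in~\cite{Tao}; the link between such estimates and the counting of preimages is due to Tao~\cite{TaoBlog}. We also recall an announcement of positive density by L.~Mazur in 2026, which we have not been able to consult.

Section~\ref{sec:lemmas} collects standard tools. Section~\ref{sec:reduction} derives the three theorems from the four propositions, and each of the remaining sections proves one proposition.

\section{Lemmas}\label{sec:lemmas}
The map $T$ extends to the $2$-adic integers. Let $\nu_j(x)$ be the number of odd terms among $x,Tx,\dots,T^{j-1}x$. By induction,
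\begin{equation}\label{eq:affine}
T^jx=\frac{3^{\nu_j(x)}}{2^j}\,x+\rho_j(x),\qquad\rho_j(x)=\sum_{\substack{0\le i<j\\T^ix\text{ odd}}}\frac{3^{\nu_j(x)-\nu_{i+1}(x)}}{2^{j-i}}.
\end{equation}

\begin{lem}\label{lem:parity}
The parities of $x,\dots,T^{j-1}x$ depend only on $x\bmod2^j$, and they define a bijection $\Z/2^j\Z\to\{0,1\}^j$. For a uniformly random residue, $\nu_j>0.52j$ holds with probability at most $e^{-cj}$, and $\E\rho_j=j/4$.
\end{lem}

The first assertion is from~\cite{Ter,Eve}. The others follow from Hoeffding's inequality and~\eqref{eq:affine}.

For a function $F$ of $s\ge2$ independent random variables, the box norm is defined by
\[
\|F\|_\square^{2^s}=\E\prod_{\omega\in\{0,1\}^s}\mathsf C^{|\omega|}F(X_1^{\omega_1},\dots,X_s^{\omega_s}),
\]
where $X_i^0,X_i^1$ are independent copies of $X_i$.

\begin{lem}\label{lem:box}
If $|D_i|\le1$ and $D_i$ does not depend on $X_i$, then $|\E\,FD_1\cdots D_s|\le\|F\|_\square$. If the law of each $X_i$ is at most $C\mu_i$, then $\|F\|_\square^{2^s}$ is at most $C^{2s}$ times the same expression formed with the measures $\mu_i$.
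\end{lem}
\begin{proof}
The first claim follows from $s$ applications of the Cauchy--Schwarz inequality. For fixed $X_i^0,X_i^1$, the average over the other variables is nonnegative. We may therefore enlarge the measures one at a time.
\end{proof}

The $s$-cylindrical functions are closed under products, averages, conjugation and substitutions $n\mapsto dn+x$. They are also $(s+1)$-cylindrical. We use three kinds of examples.
\begin{itemize}
\item The characters $\e(\xi n)$ are $s$-cylindrical, and hence so is $\chi/q$.
\item The function $n^{\beta-1}$ on $n\ge1$ is the restriction of an $s$-cylindrical function. Indeed, $(1+|n|)^{\beta-1}$ is positive definite by P\'olya's criterion.
\item Let $\Theta$ be a homomorphism from $\Z$ to a compact abelian group, let $|g|\le1$ on that group, and define the \emph{dual function}
\[
\mathcal Dg(y)=\int\prod_{\omega\ne0}\mathsf C^{|\omega|}g(y+\omega\cdot z)\,dz.
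\]
Then $n\mapsto\mathcal Dg(y+\Theta(n))$ is $s$-cylindrical. After the substitution $z_i\mapsto z_i-\Theta(h_i)$, the factor indexed by $\omega$ does not depend on any $h_i$ with $\omega_i=1$.
\end{itemize}

\begin{lem}\label{lem:gowers}
Let $F,F_1,\dots,F_t$ be supported on $[N]$ and bounded by $1$.
\begin{enumerate}
\item[(i)] For every $s$-cylindrical $D$ we have $\sum_nF(n)D(n)\ll N\|F\|_{U^s[N]}$.
\item[(ii)] For some $s$-cylindrical $D$ we have $N\|F\|_{U^s[N]}^{2^s}\ll|\sum_nF(n)D(n)|$.
\item[(iii)] In the setting of Theorem~\ref{thm:linear},
\[
\sum_{n\in\Omega\cap\Z^d}\prod_iF_i(\psi_i(n))\ll N^d\min_i\|F_i\|_{U^{t+1}[N]}^{1/2}+N^{d-1}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $m\ge1$ be fixed, and let $h_1,\dots,h_s$ be uniform on $[H]$, where $H\le N$. The law of $m(h_i^0-h_i^1)$ is positive definite and at most $1/H$ at each point. Enlarging these laws one at a time gives
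\[
\sum_{x\in\Z}\|F(x+m(h_1+\dots+h_s))\|_\square^{2^s}\ll H^{-s}N^{s+1}\|F\|_{U^s[N]}^{2^s}.
\]
Only $O(N)$ values of $x$ contribute, so H\"older's inequality yields
\begin{equation}\label{eq:local}
\sum_{x\in\Z}\|F(x+m(h_1+\dots+h_s))\|_\square\ll\frac{N^2}H\|F\|_{U^s[N]}.
\end{equation}
For (i), shift $n$ by $h_1+\dots+h_s$, and use Lemma~\ref{lem:box} and~\eqref{eq:local} with $m=1$ and $H=N$. For (ii), take the dual function of $F$ on $\Z/2^sN\Z$.

For (iii), put $s=t+1$ and suppose that the minimum is attained at $i=1$. Choose $v_1,\dots,v_s\in\Z^d$ on which the linear part of $\psi_1$ takes a common value $m\ge1$, and such that the linear part of $\psi_i$ vanishes at $v_i$ for $2\le i\le t$. Shifting $n$ by $\sum h_iv_i$ costs $O(HN^{d-1})$. By Lemma~\ref{lem:box} and~\eqref{eq:local}, the average of the shifted sums is $\ll N^{d+1}H^{-1}\|F_1\|_{U^s[N]}$. Now take $H=\lceil N\|F_1\|_{U^s[N]}^{1/2}\rceil$.
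\end{proof}

We also need Brun's pure sieve.

\begin{lem}\label{lem:sieve}
Let $m\le N^{1/2}$. For each prime $p<Q$ with $p\nmid m$, let $\omega_p=O(1)$ residue classes modulo $p$ be given. Among the $x\in[N]$ in a given class modulo $m$, the proportion avoiding all these classes is $\prod_p(1-\omega_p/p)+O(\exp(-\sqrt{\log N}))$. Moreover, there are coefficients $\gamma_d\ll\log N$ such that
\[
\sum_{n\le N}\Bigl|\Lambda_Q(n)-\sum_{d\mid n,\ d\le N^{1/2}}\gamma_d\Bigr|\ll N\exp(-\sqrt{\log N}).
\]
\end{lem}
\begin{proof}
Truncate the inclusion--exclusion formula to sets of fewer than $\ell=\lceil\sqrt{\log N}\rceil$ primes. By the Bonferroni inequalities, the error is bounded by the term of order $\ell$. The moduli involved are at most $Q^\ell=N^{o(1)}$, so the mean error is $O(\cL)^\ell/\ell!+O(N^{-1/3})$. The same bound applies to the truncation of the product.
\end{proof}

The last lemma contains the deep input on primes.

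\begin{lem}\label{lem:leng}
For every $s\ge2$ there is $c>0$ such that $\|\Lambda-\Lambda_S\|_{U^s[N]}\ll\exp(-(\log N)^c)$. If $\chi$ exists, then $\|\Lambda_S-\Lambda_Q\|_{U^s[N]}\ll q^{-c}$, and $q\gg_A(\log N)^A$ for all $A$.
\end{lem}

The first estimate is due to Leng~\cite[Section~5]{Len} and uses the inverse theorem of Leng, Sah and Sawhney~\cite{LSS}; see also~\cite[Lemma~3.1]{KMTT}. The second is~\cite[Theorem~2.5]{TT}, and the third is Siegel's theorem.

\section{Reduction of the problem}\label{sec:reduction}
\subsection{Deducing Theorem~\ref{thm:gowers} from Propositions~\ref{prp:windows} and~\ref{prp:fibres}}
We first express $f$ by windows. For an index $1\le i<I$ of a path we have $1/N\le\alpha_i\le1/K_i$. Hence every arc $U\subseteq\T$ satisfies
\begin{equation}\label{eq:arc}
|\{n\le N:\alpha_in\in U\}|\ll N(|U|+\alpha_i).
\end{equation}

Fix a large $B$ and put $C_i=\lambda^{Bi}$. We try to attach a path to $n\le N$ by setting $a_i=\nu_{b_i}(n)$ at each step. Put
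\[
y_i=T^{b_i}n,\qquad c_i=y_i-\lfloor\theta_in\rfloor=\lceil\rho_{b_i}(n)\rceil.
\]
Then $c_0=0$ and $\rho_{b_i}(n)=c_i-\{\theta_in\}$. By~\eqref{eq:affine},
\begin{equation}\label{eq:transition}
a_{i+1}=a_i+\nu_{L_i}(y_i),\qquad c_{i+1}=\Bigl\lceil\frac{\theta_{i+1}}{\theta_i}\bigl(c_i-\{\theta_in\}\bigr)+\rho_{L_i}(y_i)\Bigr\rceil.
\end{equation}
We say that step $i$ \emph{succeeds} if $\nu_{L_i}(y_i)\le0.52L_i$ and $\rho_{L_i}(y_i)\le C_{i+1}/2$. As long as the steps succeed we have $0\le c_i\le C_i$. Call $n$ \emph{good} if they succeed until a path is complete.

Suppose that the first failure occurs at step $i$. Since $b_i\le6\lambda$, there are $O(\lambda^2C_i)$ possibilities for $(a_i,b_i,c_i)$. For each of them, $\lfloor\theta_in\rfloor+c_i$ lies in a given class modulo $K_i$ for $O(N/K_i)$ values of $n\le N$. This is clear for $i=0$ and follows from~\eqref{eq:arc} otherwise. We have $L_i\gg\cL^4$ and $C_i\le\exp(O(\cL^2))$. By Lemma~\ref{lem:parity} and Markov's inequality, the number of $n\le N$ that are not good is therefore
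\[
\ll N\sum_{i\ll\cL}\lambda^2C_i\bigl(\exp(-c\cL^4)+\lambda/C_{i+1}\bigr)\ll N\lambda^{4-B}.
\]

Now fix a path and integers $0\le c_i\le C_i$. There are $\exp(O(\cL^3))$ such data. By induction on $i$, an integer $n$ is good with these data exactly when, for each $i<I$, step $i$ succeeds and~\eqref{eq:transition} holds with $y_i$ replaced by $\lfloor\theta_in\rfloor+c_i$. For $i=0$ this is a condition on $n\bmod K_0$. For $i\ge1$ it is a condition on $\theta_in\bmod K_i$, which defines an interval inside each unit interval. It therefore says that $\alpha_in\in U_i$, where $U_i$ is a union of at most $K_i$ arcs. For these $n$ we have $f(n)=f(\lfloor\theta_In\rfloor+c_I)$.

Let $W_i$ be the average of $1_{U_i}$ over translations by at most $2^{-\Delta}/K_i$. Its Lipschitz constant is $O(2^\Delta K_i)$. By~\eqref{eq:arc} and $\theta_i\le2^{-\Delta}$, we have $W_i(\alpha_in)=1_{U_i}(\alpha_in)$ for all but $O(N2^{-\Delta})$ integers $n\le N$.

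The function $f(\lfloor\theta_In\rfloor+c_I)$, with $f(0)=0$, is constant on each of $O(2^\Delta)$ intervals that partition $[N]$. On $[N]$, its product with the condition modulo $K_0$ therefore has the form $\int\e(\xi n)\,d\mu(\xi)$, where $\mu$ has total variation $\exp(O(\cL^4))$. We absorb $\e(\xi n)$ into $D$, apply Proposition~\ref{prp:windows} and sum over the data. Since $B$ is arbitrary, we get
\begin{equation}\label{eq:sharp}
\sum_{n\le N}(\Lambda-\Lambda^\sharp)(n)f(n)D(n)\ll_AN(\log N)^{-A}
\end{equation}
for every $s$-cylindrical $D$.

Next we remove the exceptional character. Let $q'$ be the odd part of $q$. It is squarefree, and $q/q'\le8$. Put $g=\Lambda_Q\chi/\log N$ and $H=\lfloor q^{2^{-s-3}}\rfloor$. Applying Lemma~\ref{lem:sieve} in each class modulo $2^jq'$, we bound the left side of~\eqref{eq:corr} by
\[
\Bigl|\E_{x\bmod q'}\prod_{h\in\mathcal B}\Bigl(\frac{x+h}{q'}\Bigr)\Bigr|+O\bigl(\exp(-\sqrt{\log N})\bigr).
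\]
Fix $h_0\in\mathcal B$. The product of the differences $h-h_0$ with $h\in\mathcal B\setminus\{h_0\}$ is nonzero and $O(q^{1/8})$. Each prime $p\mid q'$ not dividing it contributes a factor at most $2^sp^{-1/2}$, by Weil's bound. The average is thus $O(q^{-1/3})$, and~\eqref{eq:corr} holds. We absorb $n^{\beta-1}$ into $D$. Proposition~\ref{prp:fibres} and Siegel's theorem then show that~\eqref{eq:sharp} holds with $\Lambda_Q$ in place of $\Lambda^\sharp$. By Lemma~\ref{lem:gowers}(ii),
\begin{equation}\label{eq:Q}
\|(\Lambda-\Lambda_Q)f\|_{U^s[N]}\ll_A(\log N)^{-A}.
\end{equation}

Finally, let $2\le z<z'\le\min(z^2,Q)$. We claim that
\begin{equation}\label{eq:zz}
\|(\Lambda_{z'}-\Lambda_z)f\|_{U^s[N]}\ll z^{-c}.
\end{equation}
We may assume that $z$ is large. Put $H=\lfloor\sqrt z\rfloor$ and $g=(\Lambda_{z'}-\Lambda_z)/(C\log z)$, with a constant $C$ such that $|g|\le1$. The elements of $\mathcal B$ are distinct modulo every prime $p\ge z$. By Lemma~\ref{lem:sieve}, the left side of~\eqref{eq:corr} is at most
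\[
\Bigl|\sum_{\mathcal S\subseteq\mathcal B}(-1)^{|\mathcal S|}\prod_{z\le p<z'}\frac{1-|\mathcal S|/p}{(1-1/p)^{|\mathcal S|}}\Bigr|+O\bigl(\exp(-\sqrt{\log N})\bigr)\ll\frac1z,
\]
because each product is $1+O(1/z)$. Proposition~\ref{prp:fibres} and Lemma~\ref{lem:gowers}(ii) give~\eqref{eq:zz}. Summing~\eqref{eq:zz} over $z=w,w^2,w^4,\dots$ and adding~\eqref{eq:Q} proves Theorem~\ref{thm:gowers}.

\subsection{Deducing Theorem~\ref{thm:linear}}
By Theorem~\ref{thm:gowers} and Lemma~\ref{lem:gowers}(iii), we may replace $\Lambda$ by $\Lambda_Q$ in each factor, with an error $o(N^d)$. By~\eqref{eq:zz}, replacing $\Lambda_{z'}$ by $\Lambda_z$ in all factors costs $O(N^d(\log z)^tz^{-c})$. For any fixed $w$ we may therefore replace $\Lambda$ by $\Lambda_w$, with an error $O(N^dw^{-c})+o(N^d)$.

The function $\prod_i\Lambda_w(\psi_i(n))$ is periodic, with mean $\prod_{p<w}\beta_p$. By Proposition~\ref{prp:merge}, a bounded shift of $n$ changes $1_\Omega(n)\prod_if_i(\psi_i(n))$ at only $o(N^d)$ points. Averaging over the shifts in one period replaces the periodic function by its mean. It remains to let $w\to\infty$.

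\subsection{Deducing Theorem 1}
Let $f=1_\cA$, which is invariant. We first show that, uniformly in $|\xi|\le1/2$,
\begin{equation}\label{eq:fourier}
\sum_{n\le N}\bigl(f(n)-\delta(N)\bigr)\e(\xi n)=o(N).
\end{equation}
We argue along a sequence of pairs $(N,\xi)$ and pass to subsequences freely. If $\xi$ stays away from $0$, multiply the sum by $1-\e(\xi)$ and use Proposition~\ref{prp:merge}.

Now let $\xi\to0$, and put $F_N(x)=f(\lceil Nx\rceil)$ for $x>0$. We have $f(2n)=f(n)$ for all $n$, and $f(3n+1)=f(n)$ for odd $n$. By Proposition~\ref{prp:merge}, $F_N(\theta x)-F_N(x)\to0$ locally in $L^1$ for $\theta=2$ and $\theta=3$. The same then holds for all $\theta$ in the dense group $2^{\Z}3^{\Z}$. Every weak-$*$ limit of $F_N$ is thus constant, and this gives~\eqref{eq:fourier} when $N\xi$ is bounded.

If $|N\xi|\to\infty$, we use the relation
\[
\int_0^1F_N(x)\e(N\xi x)\,dx=\int_0^1F_N(x)\e(\theta N\xi x)\,dx+O(|\theta-1|)+o(1)
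\]
for $m$ distinct values $\theta\in2^{\Z}3^{\Z}$ within $1/m$ of $1$. The corresponding exponentials are asymptotically orthonormal. By Bessel's inequality, the left side is $O(m^{-1/2})+o(1)$. Since $m$ is arbitrary, \eqref{eq:fourier} follows.

By~\eqref{eq:fourier} and Parseval's identity, the equation $n_1+n_2+n_3=N$ has $(\frac12\delta(N)^3+o(1))N^2$ solutions in $\cA$. We apply Theorem~\ref{thm:linear} to the forms $n_1$, $n_2$ and $N-n_1-n_2$, for which $\prod_p\beta_p=\mathfrak S(N)$. Proper prime powers contribute $o(N^2)$, so we obtain the asymptotic formula. Its main term is $\gg N^2$ for odd $N$, by Proposition~\ref{prp:density}.

By Proposition~\ref{prp:density} and the counting form of Szemer\'edi's theorem, $\cA\cap[N]$ contains $\gg_kN^2$ progressions of length $k$. The forms $n+im$, $0\le i<k$, have $\prod_p\beta_p>0$. Theorem~\ref{thm:linear} therefore gives the last assertion of Theorem~1.

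\section{Proof of Proposition~\ref{prp:windows}}
Fix a path. Sort the indices $1\le i<I$ by depth and distribute them cyclically among $J$ \emph{classes} $\cC_1,\dots,\cC_J$. Two indices in the same class then have depths differing by a factor greater than $900$. For a class $\cC$, or for $\cC=\emptyset$, put
\[
\Theta_\cC(n)=(\alpha_in)_{i\in\cC}\in\T^\cC,\qquad K_\cC=\prod_{i\in\cC}K_i.
\]
A \emph{$\kappa$-box} in $\T^\cC$ is a product of arcs of lengths $\kappa/K_i$. A \emph{frequency} on a set of indices is an integer vector $k$ with $|k_i|<K_i$. We write $\xi_k=\sum k_i\alpha_i$, and $t(k)$ for the greatest depth of an index with $k_i\ne0$.

\subsection{Independence of two classes}
\begin{lem}\label{lem:minor}
Let $k\ne0$ be a frequency on a union of two classes. Then there are a number $E$ with $t(k)/900\le E\le\lambda/60$ and a positive integer $m\le2^{7E}$ such that
\[
2^{20E}/N\le\|m\xi_k\|\le2^{-20E}.
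\]
\end{lem}
\begin{proof}
We consider only indices with $k_i\ne0$. Write $t=t(k)$, so that $t\le\lambda/2$. At most two indices have their depth in $[t/900,t]$, and one of them has depth $t$. We can thus choose $E\in\{t/30,t/900\}$ such that no depth lies in $(E,30E)$.

Write $\xi_k=\xi'+\xi''+\xi'''$, collecting the terms with $u_i\le E$, with $t_i\ge30E$, and with $\lambda-u_i\le E$, respectively. For the terms of $\xi'$ we have $b_{i+1}\le6u_i+L_i\le7E$. Hence $m\xi'\in\Z$ for $m=2^{\lfloor7E\rfloor}$. Since $|k_i\alpha_i|<2^{-u_i}$ and $u_{i+1}\ge u_i+1$, we have
\[
|\xi''|\le2^{1-30E},\qquad|\xi'''|\le2^{1+E}/N.
\]
It therefore suffices to prove $|\xi''|\ge2^{29E}/N$.

Let $i$ be the least index occurring in $\xi''$. The terms with $u_j>u_i+t_i/2$ contribute at most $2^{1-u_i-t_i/2}$. Any other index $j>i$ has its depth in $[t_i/2,3t_i/2]$, so there is at most one such $j$. If there is none, or if $u_j\ge u_i+L_i+1$, then the remaining part of $\xi''$ has modulus at least $\alpha_i/2$.

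Otherwise $b_{j+1}-b_i\le6(L_i+1)+L_j\le9\varepsilon t_i$, by~\eqref{eq:steps}. The number $k_i\alpha_i+k_j\alpha_j$ is an integer multiple of $3^{a_i}2^{-b_{j+1}}$. It is nonzero, because $k_i\alpha_i$ lies in $2^{-b_j}\Z$ while $k_j\alpha_j$ does not. So its modulus is at least $2^{-u_i-9\varepsilon t_i}$.

In all cases $|\xi''|\ge2^{-u_i-10\varepsilon t_i}\ge2^{(1-10\varepsilon)t_i}/N\ge2^{29E}/N$.
\end{proof}

For integers $d,d'$ and $H\ge1$, let $Z(d,d')$ be the least number such that
\begin{equation}\label{eq:Z}
|\{h\in[H]:\Theta_\cC(dh)\in B,\ \Theta_{\cC'}(d'h)\in B'\}|\le Z(d,d')\,\frac H{K_\cC K_{\cC'}}
\end{equation}
for all $1$-boxes $B$ and $B'$. Here $\cC$ is a class, and $\cC'$ is a class or empty.

\begin{lem}\label{lem:count}
Let $P\ge1$, $H\ge N^{1/4}$ and $HP\gtrsim N$.
\begin{enumerate}
\item[(i)] If $\cC\ne\cC'$, then $\E_{P\le d<2P}Z(d,d)\lesssim1$.
\item[(ii)] If $P\ge N^{1/4}$, then $\E_{P\le d,d'<2P}Z(d,d')\lesssim1$.
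\end{enumerate}
\end{lem}
\begin{proof}
Majorize each arc of length $1/K_i$ by $\pi^2/(4K_i)$ times a translate of the Fej\'er kernel of order $K_i$. Majorize $1_{[H]}$ by a nonnegative function with sum $O(H)$ whose Fourier transform is supported in $\|\xi\|\le1/H$. This gives
\[
Z(d,d')\lesssim|\{(k,k'):\|d\xi_k+d'\xi_{k'}\|\le1/H\}|,
\]
where $k$ and $k'$ are frequencies on $\cC$ and $\cC'$. The zero pair contributes $1$. The depths in a class are lacunary, so at most $2^{3\varepsilon t}$ pairs have greatest depth $t$. There are fewer than $I$ values of $t$, and $3\varepsilon<1/900$. It is thus enough to show that each such pair is counted with probability $\lesssim2^{-t/900}$.

In case (ii) we may assume by symmetry that $t(k)=t$. We fix $d'$ and apply Lemma~\ref{lem:minor} to $k$. In case (i) we apply it to the frequency $(k,k')$ on $\cC\cup\cC'$. Let $\zeta\in[2^{20E}/N,2^{-20E}]$ be the distance to $\Z$ provided by that lemma. If the pair is counted, then $\|d\zeta+\gamma\|\le2^{7E}/H$, where $\gamma$ does not depend on $d$, and $\gamma=0$ in case (i). The proportion of such $d$ is
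\[
\ll\frac{\zeta P+1}P\Bigl(\frac{2^{7E}}{H\zeta}+1\Bigr)=\frac{2^{7E}}H+\zeta+\frac{2^{7E}}{HP\zeta}+\frac1P\lesssim2^{-E}+\frac1P.
\]
This suffices if $P\ge2^E$, which always holds in case (ii). In case (i) with $P<2^E$, we have $\|d\zeta\|=d\zeta\ge2^{20E}P/N$. The pair can then be counted only if $2^{13E}\le N/(HP)\lesssim1$, and in that event the required bound is trivial.
\end{proof}

Taking $P=1$, $H=N$ and $\cC'=\emptyset$, we find that every $1$-box $B$ satisfies
\begin{equation}\label{eq:single}
|\{n\le N:\Theta_\cC(n)\in B\}|\lesssim N/K_\cC.
\end{equation}

\subsection{Cutting away windows}
We may enlarge $s$, so assume that $s\ge2J$. Write $\Theta_j=\Theta_{\cC_j}$. A function $F$ on $\T^{\cC_j}$ is \emph{regular} if $|F|\le1$ and $|F(y)-F(y')|\lesssim\max_iK_i\|y_i-y_i'\|$. Let $b=\Lambda-\Lambda_Q$; if $\chi$ exists and $q\lesssim1$, we also allow $b=\Lambda-\Lambda_S$. For an $s$-cylindrical $D$, put
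\[
\Phi(F_1,\dots,F_J)=\frac1N\sum_{n\le N}b(n)G(n),\qquad G(n)=D(n)\prod_{j=1}^JF_j(\Theta_j(n)).
\]

\begin{lem}\label{lem:cut}
If $F_1,\dots,F_J$ are regular and $|\Phi(F_1,\dots,F_J)|\gtrsim1$, then $\|F_j\|_{U^s}\gtrsim1$ for each $j$.
\end{lem}
\begin{proof}
We treat $j=1$. Either $\Lambda$ or $\Lambda_Q$ has correlation $\gtrsim N$ with $G$, possibly after $D$ has been multiplied by $\chi(n)n^{\beta-1}/q$. To $\Lambda_Q$ we apply Lemma~\ref{lem:sieve}. To $\Lambda$ we apply Vaughan's identity~\cite[Section~13.4]{IK} with both parameters equal to $N^{1/3}$, followed by partial summation in the type~I sums and the Cauchy--Schwarz inequality in the type~II sum. After a dyadic decomposition we obtain $P\in[1,N^{2/3}]$ and $\eta\gtrsim1$ such that, with $M=N/P$, either
\[
\E_{P\le d<2P}\Bigl|\sum_mG(dm)\Bigr|\ge2\eta M,
\]
or $P\ge N^{1/4}$ and
\[
\E_{P\le d,d'<2P}\Bigl|\sum_mG(dm)\overline{G(d'm)}\Bigr|\ge2\eta M.
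\]
Here $m$ runs through a subinterval of $[M]$ that may depend on $d$ and $d'$.

The inner sum has modulus at least $\eta M$ for a proportion at least $\eta$ of the parameters. Its summand has the form
\[
F_1(\Theta_1(dm))\,D'(m)\prod_{l=1}^sV_l(\Xi_l(m)),
\]
where $D'$ is $s$-cylindrical. Each factor $V_l(\Xi_l(m))$ is either $F_j(\Theta_j(dm))$ with $j\ne1$, or the conjugate of $F_j(\Theta_j(d'm))$, or the constant $1$, which we attach to the empty class.

Put $H=\lfloor\eta M/(8s)\rfloor$. By Lemma~\ref{lem:count} and Markov's inequality, we can fix the parameters so that the inner sum is large and~\eqref{eq:Z} holds with $Z\lesssim1$ for each of the $s$ pairs $(\Theta_1(dh),\Xi_l(h))$.

Choose $\kappa\gtrsim1$, the reciprocal of an integer, such that every $F_j$ varies by at most $\eta/(8s)$ on each $\kappa$-box. Partition the torus $\T^\cC$ belonging to $\Xi_l$ into $\kappa$-boxes. There are at most $\kappa^{-I}K_\cC\lesssim K_\cC$ of them. Let $\cH_l$ be the set of $h\in[H]$ for which $\Xi_l(h)$ falls into the most popular box. Then $|\cH_l|\gtrsim H/K_\cC$.

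Let $h_l$ be uniform on $\cH_l$. By~\eqref{eq:Z}, the point $\Theta_1(dh_l)$ lies in any given $1$-box with probability $\lesssim1/K_{\cC_1}$. Let $z_l$ be uniform on the $\kappa$-box centred at the origin of $\T^{\cC_1}$, all these variables being independent. Then
\[
Y_l=\Theta_1(dh_l)+z_l
\]
has density $\lesssim1$ with respect to Haar measure.

Shifting $m$ by $h_1+\dots+h_s$ changes the inner sum by at most $\eta M/4$. So for some $m$, the expected value of the summand at $m+h_1+\dots+h_s$ has modulus at least $3\eta/4$. Inside $V_l$ we replace $h_l$ by a fixed element of $\cH_l$, and to the argument of $F_1$ we add $z_1+\dots+z_s$. The total error is at most $\eta/4$. Now $V_l$ no longer depends on $(h_l,z_l)$, and $D'$ is cylindrical. The first part of Lemma~\ref{lem:box} gives
\[
\|F_1(\Theta_1(dm)+Y_1+\dots+Y_s)\|_\square\ge\eta/2.
\]
By the second part, we may replace the laws of the $Y_l$ by Haar measure at the cost of a factor $\lesssim1$. The resulting box norm is $\|F_1\|_{U^s}$.
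\end{proof}

\subsection{Replacing windows by dual functions}
\begin{lem}\label{lem:stash}
If $F_1,\dots,F_J$ are regular and $|\Phi(F_1,\dots,F_J)|\gtrsim1$, then $\|b\|_{U^s[N]}\gtrsim1$.
\end{lem}
\begin{proof}
Write $\Phi(F,F_2,\dots,F_J)=\int F\,d\mu$, where $\mu$ is a complex measure on $\T^{\cC_1}$. Its total variation is $O(\log N)$. By~\eqref{eq:single}, $|\mu|(B)\lesssim1/K_{\cC_1}$ for every $1$-box $B$.

Let $\varphi$ be the uniform probability density on the $\kappa$-box centred at the origin, and put $g=\mu*\varphi$. Then $\int F*\varphi\,d\mu=\int Fg$ for all bounded $F$. Since $F_1$ is regular, we can choose $\kappa\gtrsim1$ so that $|\int F_1g|\gtrsim1$. It follows that
\[
1\lesssim\|g\|_2\le\|g\|_\infty\lesssim1.
\]
Note also that $F*\varphi$ is regular whenever $|F|\le1$.

Put $g_1=g/\|g\|_\infty$. Then
\[
\Phi(\overline{g_1}*\varphi,F_2,\dots,F_J)=\|g\|_2^2/\|g\|_\infty\gtrsim1.
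\]
Lemma~\ref{lem:cut} and the triangle inequality give $\|g_1\|_{U^s}\ge\|\overline{g_1}*\varphi\|_{U^s}\gtrsim1$. Hence the regular function $F_1'=(\mathcal Dg_1)*\varphi$ satisfies
\[
\Phi(F_1',F_2,\dots,F_J)=\|g\|_\infty\|g_1\|_{U^s}^{2^s}\gtrsim1.
\]
Moreover, $F_1'\circ\Theta_1$ is $s$-cylindrical.

We repeat this step for $j=2,\dots,J$. Since $J$ is a constant, we arrive at $|\Phi(F_1',\dots,F_J')|\gtrsim1$. The corresponding function $G$ is now $s$-cylindrical, and Lemma~\ref{lem:gowers}(i) completes the proof.
\end{proof}

We can now prove Proposition~\ref{prp:windows}. The products $F_j(y)=\prod_{i\in\cC_j}W_i(y_i)$ are regular, and all constants above are uniform in the path. Suppose that~\eqref{eq:windows} fails for $\Lambda^\sharp=\Lambda_Q$ and some choice of the path, $D$ and $W_i$. Then $\|\Lambda-\Lambda_Q\|_{U^s[N]}\gtrsim1$ by Lemma~\ref{lem:stash}. By Lemma~\ref{lem:leng}, the character $\chi$ exists and $q\lesssim1$.

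Lemma~\ref{lem:stash} is therefore available for $b=\Lambda-\Lambda_S$. If~\eqref{eq:windows} also failed for $\Lambda^\sharp=\Lambda_S$ and some choice of the data, we would obtain $\|\Lambda-\Lambda_S\|_{U^s[N]}\gtrsim1$. For large $N$ this contradicts Lemma~\ref{lem:leng}.\qed

\section{Proof of Proposition~\ref{prp:fibres}}
Put $\sigma=2^{-s-1}$. Call $n$ \emph{typical} if $\nu_j(n)\le0.52j$ and $\rho_j(n)\le H^\sigma$. By Lemma~\ref{lem:parity}, the other $n\le N$ number $O(NH^{-c})$, and we discard them. Up to an error $O(H)$, the remaining sum is
\begin{equation}\label{eq:fibre}
\sum_{x\le N}\E_{h\in[H]^s}\,(1_{\mathrm{typical}}\,gfD)(x+h_1+\dots+h_s).
\end{equation}

For given $x$, partition the $y\in[sH]$ with $x+y$ typical according to the pair $(\nu_j(x+y),T^j(x+y))$. For typical integers, the slope in~\eqref{eq:affine} is at most $2^{-j/6}\le1/H$. Hence there are only $O(jH^\sigma)$ parts. The function $f(x+y)$ is constant on each part. Since $T^j(n+2^j)=T^jn+3^{\nu_j(n)}$, the partition depends only on the class $r$ of $x$ modulo $2^j$.

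By Lemma~\ref{lem:box}, a part $S$ contributes at most $\|g_{x,S}\|_\square$ to the average in~\eqref{eq:fibre}, where
\[
g_{x,S}(h)=g(x+h_1+\dots+h_s)\,1_S(h_1+\dots+h_s).
\]
We expand $\|g_{x,S}\|_\square^{2^s}$ and average over $x\equiv r\bmod2^j$. The $2^s$ sums $h_1^{\omega_1}+\dots+h_s^{\omega_s}$ are distinct except with probability $O(1/H)$. By~\eqref{eq:corr}, the result is $O(1/H)$. H\"older's inequality now bounds~\eqref{eq:fibre} by $O(NjH^\sigma H^{-2\sigma})$, which is enough.\qed

\section{Proof of Proposition~\ref{prp:merge}}
Let $x$ be uniform in $\Z_2$, put $x_j=T^jx$ and $y_j=T^j(x+1)$, and let $\mathcal F_j$ be the $\sigma$-algebra generated by $x\bmod2^j$. Given $\mathcal F_j$, each of $x_j$ and $y_j$ is uniform in $\Z_2$, and
\[
y_j=3^{k_j}x_j+c_j,\qquad k_j=\nu_j(x+1)-\nu_j(x),
\]
where $k_j$ and $c_j$ are $\mathcal F_j$-measurable. If $k_j=0$, then $c_j\in\Z$. We say that the orbits \emph{merge} when $(k_j,c_j)=(0,0)$. Merging by time $j$ is a congruence condition on $x$, so it suffices to show that the orbits merge almost surely.

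\subsection{Merging is possible from every state $(0,c)$}
The parity of one orbit may be prescribed at each step. By symmetry let $y=x+c$ with $c>0$, and use induction on $c$. If $c=1$, take $x\equiv4\bmod8$; the orbits merge after three steps. If $c$ is even, take $x$ even, which halves $c$.

If $c>1$ is odd, take $x$ odd. The new pair satisfies $x=3y-d$ with $d=(3c-1)/2$. While $d$ is even, take both terms even, which halves $d$. When $d$ is odd, take $y$ odd. This leads to the state $(0,(d+1)/2)$, and $(d+1)/2\le(3c+1)/4<c$.

\subsection{Returning to a bounded state}
If $c_j$ is even in $\Z_2$, then $k_{j+1}=k_j$. Otherwise $k_{j+1}=k_j\pm1$ with equal probabilities. By Lemma~\ref{lem:parity}, $k$ stays constant during the next $\ell$ steps exactly when $2^\ell$ divides $y_j-x_j=(3^{k_j}-1)x_j+c_j$.

For $k_j\ne0$ this has conditional probability at most $2^{2|k_j|-\ell}$. So a stay at the level $k\ne0$ has expected length $O(|k|)$. For $k_j=0$ and $c_j\ne0$ the stay is finite, because the $2$-adic valuation of $c_j$ drops by one at each step. Until the orbits merge, $k_j$ is thus a simple random walk with finite waiting times.

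Let $\tau_1<\tau_2<\cdots$ be the times at which $k_j$ returns to $0$ from a nonzero level. Almost surely they are all finite unless the orbits merge. Call a pair $(t,\ell)$ \emph{heavy} if one of the two orbits has more than $0.52\ell$ odd terms at the times $t,\dots,t+\ell-1$. Given $\mathcal F_t$, this has probability at most $2e^{-c\ell}$. Fix $\ell_0$, and call a finite $\tau_m$ \emph{bad} if $(\tau_m-\ell,\ell)$ is heavy for some $\ell$ with $\ell_0\le\ell\le\tau_m$. At a time $j=\tau_m$ that is not bad, \eqref{eq:affine} gives
\[
|c_j|=\bigl|3^{\nu_j(x)}2^{-j}+\rho_j(x+1)-\rho_j(x)\bigr|=O_{\ell_0}(1).
\]
At such times the conditional probability of merging is bounded below. By L\'evy's zero-one law, almost surely either the orbits merge or all but finitely many $\tau_m$ are bad.

If $t+\ell$ is a return time, then either $0<|k_t|\le\ell$, or $k_t=0$ and $2^\ell\nmid c_t$. This condition is $\mathcal F_t$-measurable. An excursion of a simple random walk visits each nonzero level once on average. The expected number of $t<\tau_n$ satisfying the condition is therefore $O(n\ell^2)$. Consequently the expected number of bad times among $\tau_1,\dots,\tau_n$ is
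\[
\ll n\sum_{\ell\ge\ell_0}\ell^2e^{-c\ell}.
\]
By Fatou's lemma, the probability of never merging is $\ll\sum_{\ell\ge\ell_0}\ell^2e^{-c\ell}$. Letting $\ell_0\to\infty$ finishes the proof.\qed

\section{Proof of Proposition~\ref{prp:density}}
For a word $v=(v_1,\dots,v_n)$ of positive integers and $y\in\Z_3$, put
\[
|v|=\sum_iv_i,\qquad w(v)=\frac{3^n}{2^{|v|}},\qquad F(v)=\sum_{i=1}^n\frac{3^{i-1}}{2^{v_1+\dots+v_i}},\qquad y_v=\frac{y-F(v)}{w(v)}.
\]
Thus $y_v$ arises from $y$ by applying the maps $z\mapsto(2^{v_i}z-1)/3$ in turn. We call $v$ \emph{admissible} for $y$ if $y_v\in\Z_3$, and all sums over words are restricted to admissible words. If $y$ is a positive odd integer and $v$ is admissible, then $y_v$ is a positive odd integer and $T^{|v|}y_v=y$. In this case $y_v$ and $n$ determine $v$.

Let $\sigma_n(y)$ be the sum of $w(v)$ over the words of length $n$. It is the density, with respect to Haar measure on $\Z_3$, of $F(v)\bmod3^n$ when the letters are independent and equal $a$ with probability $2^{-a}$. We have $\sigma_{n+m}(y)=\sum_vw(v)\sigma_m(y_v)$, summed over the words of length $n$. Tao's mixing estimate~\cite[Proposition~1.14]{Tao} states that
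\begin{equation}\label{eq:tao}
\|\sigma_n-\sigma_m\|_{L^1(\Z_3)}\ll_Am^{-A}\qquad(1\le m\le n).
\end{equation}

\subsection{From a mean bound to a pointwise bound}
Call a word $v$ of length $\ell$ \emph{balanced} if $1.8\ell\le|v|\le3\ell$. This has probability $p_\ell>0$, and $1-p_\ell\ll e^{-c\ell}$. Hence $\gamma=\prod_\ell p_\ell$ is positive. Let $\cG_k$ be the set of concatenations of balanced words of lengths $1,2,\dots,k$. Its elements have length $n_k=k(k+1)/2$ and satisfy
\[
w(v)\le2^{-n_k/5},\qquad0<F(v)\le C_0:=\sum_{\ell\ge1}2^{-n_{\ell-1}/5}(3/2)^\ell.
\]
Put $\cM_kg(y)=\sum_{v\in\cG_k}w(v)g(y_v)$, so that $\int\cM_kg=p_1\cdots p_k\int g$. We claim that, for large $k$ and for $g$ of period $3^{2k+2}$,
\begin{equation}\label{eq:pointwise}
\|\cM_kg\|_\infty\ll k^2\|g\|_1.
\end{equation}
Since $\cM_kg$ is periodic, we may assume that $y$ is a positive odd integer. Fix one of the $O(k^2)$ values of $|v|$, and with it the weight $w=w(v)$. The numbers $y_v$ are distinct integers in an interval of length $C_0/w$, which exceeds the period of $g$. They therefore contribute $O(\|g\|_1)$. This proves~\eqref{eq:pointwise}.

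Define
\[
E_k(y)=|\sigma_{2k+2}(y)-\sigma_k(y)|+\sum_uw(u)\sigma_{k+1}(y_u),
\]
where $u$ runs through the unbalanced words of length $k+1$. This function has period $3^{2k+2}$, and $\|E_k\|_1\ll k^{-4}$ by~\eqref{eq:tao}. By~\eqref{eq:pointwise}, there is $k_1$ with $\sum_{k\ge k_1}\|\cM_kE_k\|_\infty\le\gamma/2$.

The periodic function $\cM_{k_1}\sigma_{k_1}$ has mean at least $\gamma$. The odd integers $(4^i-1)/3$ lie in $\cA$ and meet every residue class modulo every power of $3$ infinitely often. We can thus fix an odd $y\in\cA$ with $y>C_0+1$ and $\cM_{k_1}\sigma_{k_1}(y)\ge\gamma$. This $y$ is not a periodic point of $T$, so distinct admissible words give distinct elements $y_v$ of $\cA$.

\subsection{Counting preimages of a given size}
Let $X$ be large. Call $v$ \emph{low} if $y_{v'}<X$ for every prefix $v'$ of $v$, including $v$ itself. Call $v$ \emph{crossing} if it is not low but all its proper prefixes are. Let $R_k$ be the sum of $w(v)\sigma_k(y_v)$ over the low words $v\in\cG_k$. For large $X$ we have $R_{k_1}\ge\gamma$. Since $y_v\ge2^{n_k/5}$ on $\cG_k$, we have $R_{k_2}=0$ for some $k_2\ll\sqrt{\log X}$.

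Put $\sigma^*=\max_{1\le m\le2k_2}\sigma_m$. This function has period $X^{o(1)}$. By~\eqref{eq:tao}, it is bounded by the integrable function $\Sigma=\sigma_1+\sum_{m\ge1}|\sigma_{m+1}-\sigma_m|$, which does not depend on $X$.

For $k_1\le k<k_2$, replace $\sigma_k$ by $\sigma_{2k+2}$ in $R_k$ and expand the next $k+1$ letters. The replacement and the unbalanced extensions together cost at most $\cM_kE_k(y)$. The balanced low extensions give $R_{k+1}$. Every other extension has a unique crossing prefix $v'$, and those with a given $v'$ contribute at most $w(v')\sigma^*(y_{v'})$. We sum over $k$ and use $w(v')\le y/y_{v'}$. This gives
\begin{equation}\label{eq:flow}
\sum_{z\in\mathcal Z}\frac{\sigma^*(z)}z\ge\frac\gamma{2y},\qquad\mathcal Z=\{y_v:v\text{ crossing}\}\subseteq\cA\cap[X,\infty).
\end{equation}

If $z\in\mathcal Z$ lies in $[2^iX,2^{i+1}X)$, then $2^i$ divides $3z+1$, because the next odd term of its orbit is less than $X$. The period of $\sigma^*$ is odd and less than $X$, so this range contributes $O(2^{-i}\|\Sigma\|_1)$ to~\eqref{eq:flow}. Hence there is a constant $C$ such that
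\[
\sum_{z\in\cA,\ z\le CX}\sigma^*(z)\ge\frac{\gamma X}{4y}.
\]
The terms with $\sigma^*(z)>B$ contribute $O\bigl(CX\int_{\Sigma>B}\Sigma\bigr)$. For a large constant $B$ this is at most $\gamma X/(8y)$. Therefore $|\cA\cap[CX]|\ge\gamma X/(8yB)$ for all large $X$, which proves the proposition.\qed

\end{document}
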